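\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{nonothm}{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Qut}{Qut}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\supp}{supp}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tL}{\widetilde{\Lambda}}
\numberwithin{equation}{section}

\begin{document}

\title[Frucht's theorem and homomorphism counts]{A Frucht theorem for quantum isomorphic graphs and homomorphism counts from minor-closed classes}
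\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cF$ be a proper minor-closed class of graphs. Given finitely many finite groups, we construct graphs with these automorphism groups, and an arc-transitive graph, which all receive the same number of homomorphisms from each member of $\cF$. In particular these numbers do not determine a graph up to isomorphism, as conjectured by Roberson. The planar case gives a graph with no non-trivial automorphism whose quantum automorphism group is transitive on vertices and on arcs.
\end{abstract}

\subjclass[2020]{Primary 05C60; Secondary 05C25, 05C83, 20G42, 46L89}
\keywords{Homomorphism indistinguishability; graph minors; quantum isomorphism; Frucht's theorem}

\maketitle

\section{Introduction and motivation}

A finite graph can have any finite group as its group of automorphisms, by a theorem of Frucht \cite{Fru39}. This group, like every other invariant of the graph, can be recovered by counting. Write $\hom(F,X)$ for the number of homomorphisms from $F$ to $X$.

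\begin{nonothm}[Lov\'asz \cite{Lov67}]
Two finite graphs $X$ and $Y$ are isomorphic if and only if $\hom(F,X)=\hom(F,Y)$ for every finite graph $F$.
\end{nonothm}

When the equality is required only for $F$ in a class $\cF$, we write $X\equiv_\cF Y$. Several important relaxations of isomorphism arise in this way. Graphs of bounded treewidth give equivalence in counting logic with boundedly many variables \cite{Dvo10}, and planar graphs give quantum isomorphism \cite{MR20}. Both relations are strictly weaker than isomorphism \cite{CFI92,AMRSSV19}.

Roberson \cite{Rob22} conjectured that $\equiv_\cF$ is strictly weaker than isomorphism for every minor-closed class $\cF$ which is \emph{proper}, that is, which omits some graph. This is known as the weak form of his conjecture. The strong form compares different classes with each other and is not treated here. Neuen and Seppelt \cite{NS26} proved the weak form for graphs of bounded genus, and more generally for classes whose Robertson--Seymour decomposition needs no vortices. As far as we know, the general case has remained open. We prove it, and we show that the indistinguishable graphs can be given arbitrary automorphism groups.

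\begin{thmx}[Theorem \ref{thm:main}]\label{A}
Let $\cF$ be a proper minor-closed class of graphs and let $m\in\N$. There is a connected arc-transitive graph $X$, with more than one vertex, such that every group $G$ of order at most $m$ is the automorphism group of a connected graph $X_G$ with $X_G\equiv_\cF X$. In particular $\equiv_\cF$ is not the isomorphism relation.
\end{thmx}

For planar graphs the statement about groups concerns the gap between classical and quantum symmetry. Lupini, Man\v{c}inska and Roberson \cite{LMR20} found graphs which are quantum vertex-transitive without being vertex-transitive. The gap is wider for Hadamard graphs, any two of which are quantum isomorphic when they have the same order \cite{CM24,Gro24}, but each of these has the antipodal automorphism. The first \emph{asymmetric} graphs (those with trivial automorphism group) having quantum symmetry are due to van Dobben de Bruyn, Roberson and Schmidt \cite{DRS23}. Their quantum automorphism groups are duals of perfect groups, and have many orbits.

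Brannan, Gromada, Matsuda, Skalski and Wasilewski \cite[Theorem 6.4]{BGMSW25} obtained asymmetry and quantum transitivity together for \emph{quantum} graphs, again using duals of perfect groups. Such quantum groups cannot serve for ordinary graphs. The homogeneous components of an ergodic grading of $\mathbb C^n$ are spanned by commuting unitaries, so the dual of a non-abelian group never acts faithfully and transitively on a finite set. To our knowledge, the next theorem gives the first ordinary graph with both properties.

\begin{thmx}[Theorem \ref{thm:quantum}]\label{B}
There is an asymmetric graph which is quantum isomorphic to an arc-transitive graph, and whose quantum automorphism group is transitive on vertices and on arcs. The same holds with any prescribed finite automorphism group.
\end{thmx}

Our construction has parallels with the way the quantum Frucht theorem is proved in \cite{BGMSW25}. There the group is first realised as the joint symmetry group of some labelled data. The labels are then absorbed into a single graph by replacing \emph{vertices} with gadgets from which they can be read off. In the last section of that paper a generic choice removes accidental symmetries, and perfectness removes the classical ones. These steps have analogues in Sections \ref{sec:marked} and \ref{sec:unmarked}, with a different aim: our gadgets must be readable by isomorphisms and unreadable by homomorphism counts. For this purpose we take parity gadgets, as in \cite{CFI92,AMRSSV19}. Linear systems with no non-zero solution have been used to force asymmetry in \cite{GS96} and \cite{DRS23}. The main new ingredients are a highly symmetric system of this kind and an argument which handles vortices.

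Once the graphs of Theorem \ref{B} are available, they can serve as gadgets in a tensor formula like that of \cite[Section 5]{BGMSW25}. This gives the following.

\begin{thmx}[Theorem \ref{thm:functor}]\label{C}
To each graph $Y$ on $m\ge5$ vertices one can assign, in polynomial time, a graph $Z_Y$ on $O(m^2)$ vertices so that isomorphisms $Z_Y\to Z_{Y'}$ correspond bijectively to isomorphisms $Y\to Y'$. For fixed $m$, all the $Z_Y$ are quantum isomorphic to one vertex-transitive graph.
\end{thmx}

Thus graph isomorphism testing is no easier under the promise that the two inputs are quantum isomorphic.

Section \ref{sec:prelim} recalls the definitions and the two main external results that we use. Section \ref{sec:systems} introduces the graphs of a linear system and computes their planar counts. In Section \ref{sec:marked} we realise a given group as the stabiliser of a few marked equations, and in Section \ref{sec:unmarked} we absorb the marks and prove Theorems \ref{B} and \ref{C}. Section \ref{sec:minors} passes to arbitrary excluded minors and completes the proof of Theorem \ref{A}.

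\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, while multigraphs may have loops and parallel edges. An \emph{arc} is an ordered pair of adjacent vertices. We write $A_X$ for the adjacency matrix of $X$ and $[n]$ for $\{1,\dots,n\}$. Subsets of a finite set are identified with vectors over $\F$.

\subsection{Quantum isomorphisms and quantum automorphism groups}

A \emph{magic unitary} is a square matrix of projections in a non-zero unital C*-algebra whose rows and columns sum to $1$. A \emph{quantum isomorphism} from $X$ to $Y$ is a magic unitary $U=(U_{yx})$ with $A_YU=UA_X$; see \cite{LMR20}. This relation forces $U_{yx}U_{y'x'}=0$ whenever exactly one of $(x,x')$ and $(y,y')$ is an arc.

\begin{thm}[\cite{MR20}]\label{thm:MR}
Two graphs $X$ and $Y$ are quantum isomorphic if and only if $\hom(F,X)=\hom(F,Y)$ for every planar graph $F$.
\end{thm}

The universal quantum isomorphism from $Y$ to itself defines the quantum automorphism group $\Qut(Y)$. This is \emph{transitive on vertices} if for all vertices $u,v$ there is a quantum isomorphism $W$ from $Y$ to itself with $W_{vu}\ne0$. It is \emph{transitive on arcs} if for all arcs $(u,u')$, $(v,v')$ there is one with $W_{vu}W_{v'u'}\ne0$. The next fact is standard (compare \cite{LMR20}).

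\begin{lem}\label{lem:transfer}
If $X$ is transitive on vertices and on arcs, and $Y$ is quantum isomorphic to $X$, then $\Qut(Y)$ is transitive on vertices and on arcs.
\end{lem}
\begin{proof}
Let $U$ be a quantum isomorphism from $X$ to $Y$, and let $(u,u')$, $(v,v')$ be arcs of $Y$. Since $\sum_{x,x'}U_{ux}U_{u'x'}=1$, some arc $(x,x')$ of $X$ has $U_{ux}U_{u'x'}\ne0$. Choose an arc $(y,y')$ for $(v,v')$ in the same way, and let $g\in\Aut X$ send $(x,x')$ to $(y,y')$. Then $W_{ab}=\sum_zU_{a,gz}\otimes U_{bz}$ is a magic unitary commuting with $A_Y$, and
\[
(U_{vy}\otimes U_{ux})\,W_{vu}W_{v'u'}\,(U_{v'y'}\otimes U_{u'x'})=U_{vy}U_{v'y'}\otimes U_{ux}U_{u'x'}\ne0 .
\]
The argument for vertices is the same.
\end{proof}

\subsection{Excluded minors}

Recall that an \emph{adhesion set} of a tree decomposition is the intersection of two adjacent bags. The \emph{torso} of a bag is the graph induced on it, with each of its adhesion sets made into a clique.

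A graph is \emph{$t$-nearly embeddable} if, after deleting at most $t$ \emph{apex} vertices, it has the form $F_0\cup F_1\cup\dots\cup F_t$ with the following properties. The graph $F_0$ is embedded in a closed surface of Euler genus at most $t$. There are disjoint closed discs $D_1,\dots,D_t$ meeting $F_0$ only in vertices on their boundaries. The \emph{vortices} $F_1,\dots,F_t$ are pairwise disjoint and possibly empty, and $F_i$ meets $F_0$ exactly in the vertices $v_1,\dots,v_r$ on the boundary of $D_i$, listed in cyclic order. Finally, $F_i$ has a path decomposition $(W_1,\dots,W_r)$ with $v_j\in W_j$ and $|W_j|\le t$.

\begin{thm}[{\cite{RS03}; see also \cite[Section 12.6]{Die17}}]\label{thm:RS}
For every proper minor-closed class $\cF$ there is $t$ such that each member of $\cF$ has a tree decomposition whose adhesion sets have at most $t$ vertices and whose torsos are $t$-nearly embeddable.
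\end{thm}

\section{Graphs of linear systems}\label{sec:systems}

\begin{defn}
Let $q\ge4$. A \emph{$q$-system} is a finite set of \emph{variables}, covered by subsets of size at least $q$ called \emph{equations}, such that the incidence graph of variables and equations has no cycle of length less than $8$.
\end{defn}

Let $\st(x)$ be the union of the equations containing the variable $x$. The absence of cycles of length $4$ and $6$ has three consequences:
\begin{itemize}
\item[(S1)] two equations share at most one variable;
\item[(S2)] an equation not containing $x$ meets $\st(x)$ in at most one variable;
\item[(S3)] if $x\ne y$ lie in an equation $c$, then $\st(x)\cap\st(y)=c$.
\end{itemize}
For an equation $c$, let $h_c$ be its indicator vector on the variables, and let $\delta_c$ be the one-element set $\{c\}$. For a set $\lambda$ of equations put $h(\lambda)=\sum_{c\in\lambda}h_c$.

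\begin{defn}\label{def:X}
Fix a $q$-system, and declare some unordered pairs of distinct intersecting equations to be \emph{linked}. Let $b$ be a function from equations to $\F$. The vertices of the graph $X_b$ are the pairs $(c,a)$, where $c$ is an equation and $a\colon c\to\F$ satisfies $\sum_{x\in c}a(x)=b(c)$. The vertices $(c,a)$ and $(c',a')$ are adjacent if $c$ and $c'$ are linked and $a,a'$ agree on their common variable.
\end{defn}

So each equation is replaced by one of two gadgets, according to the value of $b$. The following objects measure whether homomorphism counts depend on $b$. They are a version for hypergraphs of the oddomorphisms of \cite{Rob22}.

\begin{defn}
A \emph{diagram} is a finite multigraph with the following labels. Each vertex $u$ has an equation $c(u)$ and a bit $\epsilon_u$, and each edge has a variable which belongs to the equations at both its ends. We require that
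\[
\partial u=\epsilon_uh_{c(u)},
\]
where $\partial u$ is the sum of the labels of the half-edges at $u$. The vertex $u$ is \emph{odd} if $\epsilon_u=1$ and \emph{even} otherwise. The \emph{charge} of the diagram is $\lambda=\sum_u\epsilon_u\delta_{c(u)}$. A graph $F$ \emph{carries} the diagram if its underlying simple graph is a subgraph of $F$.
\end{defn}

Every edge has two ends, so the charge satisfies $h(\lambda)=0$.

\begin{lem}\label{lem:count}
If every diagram carried by $F$ has charge zero, then $\hom(F,X_b)$ does not depend on $b$.
\end{lem}
\begin{proof}
Fix a map $u\mapsto c(u)$ which sends adjacent vertices of $F$ to linked equations, and let $x_{uv}$ be the variable common to $c(u)$ and $c(v)$. The homomorphisms of the form $u\mapsto(c(u),a_u)$ are the solutions of the linear system
\[
\sum_{x\in c(u)}a_u(x)=b(c(u))\quad(u\in V(F)),\qquad a_u(x_{uv})+a_v(x_{uv})=0\quad(uv\in E(F)).
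\]
The left-hand sides do not involve $b$. A linear dependency between them consists of bits $\epsilon_u$ and a set of edges which form a diagram. The corresponding sum of right-hand sides is $\sum_u\epsilon_ub(c(u))$, which vanishes by assumption. Hence the system is solvable, and it has as many solutions as it has for $b=0$. Now sum over the maps $u\mapsto c(u)$.
\end{proof}

Suppose that a diagram is embedded in a surface. Each of the following moves preserves the charge and the embeddability, and lowers the number of edges:
\begin{itemize}
\item[(R1)] delete a loop;
\item[(R2)] contract an edge between distinct vertices with the same equation, adding their bits;
\item[(R3)] if two edges $uv$ and $uw$ are consecutive around $u$ and have the same label, replace them by one edge $vw$ with that label.
\end{itemize}

\begin{lem}\label{lem:reduced}
A non-isolated vertex at which no move applies has degree at least $4$. A facial walk which passes only through such vertices has length at least $4$.
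\end{lem}
\begin{proof}
If $1\le\deg u\le3$, then $\partial u$ has fewer than $q$ elements and hence is zero. So $u$ has two half-edges with equal labels, and (R1) or (R3) applies. Along a facial walk of length $l$, consecutive vertices have different equations by (R1) and (R2), and consecutive edges have different labels by (R3). The labels therefore form a closed non-backtracking walk of length $2l$ in the incidence graph, so $2l\ge8$.
\end{proof}

The planar case is now a small cancellation argument, of the kind applied to solution groups by Slofstra and Zhang \cite{SZ24}.

\begin{prop}\label{prop:planar}
Every planar diagram over a $q$-system has charge zero. Consequently all the graphs $X_b$ are quantum isomorphic.
\end{prop}
\begin{proof}
Apply the moves for as long as possible. If a component with an edge remains, Euler's formula for this component gives
\[
\sum_u(4-\deg u)+\sum_f(4-|f|)=8,
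\]
where $|f|$ is the length of the face $f$. This contradicts Lemma \ref{lem:reduced}. So all vertices are isolated, and hence even. The second statement follows from Lemma \ref{lem:count} and Theorem \ref{thm:MR}.
\end{proof}

\section{A `marked' version of Frucht's theorem}\label{sec:marked}

In this section and the next, $q\ge5$ is odd and $n\ge4q$. Let $\Lambda$ be the bipartite graph whose vertices are the elements $i\in[n]$ and the pairs $(S,\beta)$, where $S$ is a $q$-subset of $[n]$ and $\beta\in\F$. We join $i$ to $(S,\beta)$ when $i\in S$, and we call $(S,0)$ and $(S,1)$ \emph{twins}. An automorphism of $\Lambda$ is a permutation of $[n]$ followed by the exchange of some pairs of twins.

We pass to the mod $2$ homology cover $p\colon\tL\to\Lambda$, a standard way to double the girth (see e.g.\ \cite{AGS12}). The vertices of $\tL$ over a vertex $v\ne1$ are the sets $w$ of edges of $\Lambda$ whose vertices of odd degree are $1$ and $v$. The vertices over $1$ are the elements of the cycle space $N$ of $\Lambda$. We join $w$ to $w+e$ for each edge $e$ at $p(w)$. The graph $\tL$ is connected, and $N$ acts on it by addition, freely and transitively on each fibre. A walk in $\tL$ is closed exactly when its projection uses every edge an even number of times. Each $\gamma\in\Aut\Lambda$ lifts to $\tL$, and its lifts are the maps
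\begin{equation}\label{eq:lift}
w\mapsto\gamma w+w_0,\qquad w_0\in p^{-1}(\gamma(1)).
\end{equation}
Call the vertices over $[n]$ variables and the others equations. If $p(c)=(S,\beta)$, write $S(c)=S$.

\begin{lem}\label{lem:girth}
The graph $\tL$ has girth $8$, so it is the incidence graph of a $q$-system. Its $8$-cycles are the lifts of $4$-cycles traversed twice. In particular, opposite vertices of an $8$-cycle lie in the same fibre.
\end{lem}
\begin{proof}
A cycle of $\tL$ projects to a closed non-backtracking walk which uses each of its edges at least twice. These edges contain a cycle, so there are at least four of them. If the length is $8$, they form a $4$-cycle. Conversely, a $4$-cycle traversed twice lifts to a closed walk.
\end{proof}

\begin{lem}\label{lem:lifts}
Every automorphism $\phi$ of $\tL$ has the form \eqref{eq:lift}.
\end{lem}
\begin{proof}
It suffices to show that $\phi$ maps fibres to fibres. It maps variables to variables, since variables and equations have different degrees.

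Fix a variable $x$. Two variables at distance $2$ from $x$ which lie in the same fibre are opposite on an $8$-cycle, so their images also lie in a common fibre. Hence there is a map $\sigma_x\colon[n]\to[n]$ with $p(\phi y)=\sigma_x(p(y))$ for all variables $y$ within distance $2$ of $x$. It is injective on every $q$-set containing $p(x)$, so it is a permutation.

Let $x\ne y$ lie in an equation $c$. Then $\sigma_x$ and $\sigma_y$ agree at $p(x)$ and at $p(y)$. For a $q$-set $S$ containing these two points, choose $(S,\beta)\ne p(c)$. Its lifts adjacent to $x$ and to $y$ are opposite on an $8$-cycle, so $\sigma_x(S)=\sigma_y(S)$. Varying $S$ gives $\sigma_x=\sigma_y$. By connectedness there is a single permutation $\sigma$ with $p(\phi x)=\sigma p(x)$ and $S(\phi c)=\sigma S(c)$ for all $x$ and $c$.

Now fix $d=(S,\beta)$ and let $d^*$ be its twin. We must show that
\begin{equation}\label{eq:fibre}
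p(\phi(c+C))=p(\phi c)\quad\text{for all }c\in p^{-1}(d),
\end{equation}
for every $C$ in some spanning set of $N$. By Lemma \ref{lem:girth} this holds if $C$ is a $4$-cycle through $d$. Next let $C$ be any cycle through $d$ which avoids $d^*$. Traverse $C$ twice, lift the walk starting at $c$, apply $\phi$ and project. The resulting walk is non-backtracking and uses each edge evenly. It visits the two vertices $(\sigma S,0),(\sigma S,1)$ exactly twice in total, at $p(\phi c)$ and at $p(\phi(c+C))$. Such a walk cannot visit a vertex exactly once, which proves \eqref{eq:fibre} for $C$.

These two kinds of cycles span $N$. Indeed, by adding $4$-cycles through $d$ and $d^*$ we can remove all edges at $d^*$ from an element of $N$. The graph $\Lambda-d^*$ is $2$-connected. So a cycle in it which misses $d$ can be joined to $d$ by two paths meeting only in $d$, and is therefore a sum of two cycles through $d$.
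\end{proof}

The next lemma plays the role of the generic choice in \cite[Section 6]{BGMSW25}.

\begin{lem}\label{lem:generic}
The group $\Aut\Lambda$ has at least two free orbits on $N$.
\end{lem}
\begin{proof}
An element $\alpha\in N$ is a family of even subsets $\alpha(S,\beta)\subseteq S$ with total sum zero. We first choose non-empty even sets $\theta(S)\subseteq S$ with $\sum_S\theta(S)=0$. Start with arbitrary pairs, except that for $1\le i<n$ the set $S_i=\{i,\dots,i+q-1\}$ receives $\{i+2,i+3\}$, indices being taken modulo $n$. The total is a sum of some of the pairs $\{i,i+1\}$ with $i<n$. Add each of these pairs to the corresponding $\theta(S_i)$.

Choose the even sets $\alpha(S,0)\subseteq S$ uniformly and independently, and put $\alpha(S,1)=\alpha(S,0)+\theta(S)$. Then $\alpha\in N$. Twins receive different sets, so a non-trivial automorphism fixing $\alpha$ induces a permutation $\sigma\ne1$ of $[n]$. Fix such a $\sigma$, with $\sigma(i)=j\ne i$. For each $S$ with $i\in S$ and $j\notin S$ we need
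\[
\alpha(\sigma S,0)\in\{\sigma\alpha(S,0),\sigma\alpha(S,1)\}.
\]
The sets $\sigma S$ all contain $j$, so these events are independent. Each has probability at most $1/8$, and there are $\binom{n-2}{q-1}\ge n^2$ of them. Thus $\alpha$ has a non-trivial stabiliser with probability at most $n!\,8^{-n^2}<1/2$. This leaves at least $\frac12\,16^{\binom nq}$ elements with trivial stabiliser, which is more than $|\Aut\Lambda|=n!\,2^{\binom nq}$.
\end{proof}

\begin{prop}\label{prop:marks}
Let $G$ be a group of order at most $n-2q$. There is a set $E$ of fewer than $n$ equations whose stabiliser in $\Aut\tL$ is isomorphic to $G$. For the trivial group there are two such sets which lie in different orbits of $\Aut\tL$.
\end{prop}
\begin{proof}
Let $G$ act regularly on $|G|$ of the points $2q,\dots,n$ and fix all other points of $[n]$. It acts on $\Lambda$ by $(S,\beta)\mapsto(gS,\beta)$, and faithfully on $\tL$ by $w\mapsto gw$. Let $c$ and $c'$ be the neighbours of the variable $0\in N$ lying over $(\{1,\dots,q\},0)$ and $(\{1,q+1,\dots,2q-1\},0)$. Both are fixed by $G$. For $\alpha\in N$ with trivial stabiliser put
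\[
E(\alpha)=\{c,c'\}\cup\{c+g\alpha:g\in G\}.
\]
This is a $G$-invariant set of $|G|+2<n$ equations.

Suppose that $\phi\in\Aut\tL$ maps $E(\alpha)$ onto $E(\alpha')$. By Lemma \ref{lem:lifts} it fixes $c'$, the only marked equation which is alone in its fibre. The only equation in the fibre of $c$ which meets $c'$ is $c$, so $\phi$ fixes $c$, and also their common variable $0$. Hence $\phi(w)=\gamma w$ for some $\gamma\in\Aut\Lambda$, and $\gamma\alpha\in G\alpha'$. If $\alpha'=\alpha$, this gives $\gamma\in G$. If $\alpha$ and $\alpha'$ lie in different orbits, it is impossible. Lemma \ref{lem:generic} completes the proof.
\end{proof}

\section{From a marked graph to an unmarked one}\label{sec:unmarked}

\subsection{Absorbing the marks}

Declare two intersecting equations $c,c'$ of $\tL$ to be linked if $|S(c)\cap S(c')|=1$, and form the graphs $X_b$ of Definition \ref{def:X}. For a function $s$ from variables to $\F$, put $(Ms)(c)=\sum_{x\in c}s(x)$.

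\begin{lem}\label{lem:iso}
Each $X_b$ is connected. The isomorphisms $X_b\to X_{b'}$ correspond bijectively to the pairs $(\phi,s)$ with $\phi\in\Aut\tL$ and $b'\circ\phi=b+Ms$. The pair $(\phi,s)$ acts by $(c,a)\mapsto(\phi c,(a+s)\circ\phi^{-1})$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:lifts}, $\phi$ preserves linked pairs, so each such pair $(\phi,s)$ defines an isomorphism. For the converse, consider the \emph{literal sets}
\[
L(x,\tau)=\{(c,a):x\in c,\ a(x)=\tau\},\qquad \tau\in\F .
\]
Every edge lies in exactly one literal set. So does every triangle, because $\tL$ has girth $8$. Two vertices of $L(x,\tau)$ are adjacent exactly when their sets $S(c)\setminus\{p(x)\}$ are disjoint. Since $n-1\ge4(q-1)$, any three vertices of $L(x,\tau)$ have a common neighbour in it. So $L(x,\tau)$ is connected, and any two of its edges with a common end lie in triangles which share an edge. It follows that the literal sets are the vertex sets of the classes of the equivalence relation on edges generated by lying in a common triangle. Thus isomorphisms preserve literal sets.

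Two vertices which lie in two common literal sets have the same equation, by (S1). Conversely, any two vertices with the same equation are joined by a sequence of steps which change two values, and the two ends of such a step lie in $q-2$ common literal sets. So isomorphisms preserve the partition of the vertices by equations. This also shows that $X_b$ is connected, since $\tL$ is.

Finally, two literal sets belong to the same variable exactly when they involve the same equations. An isomorphism therefore induces some $\phi\in\Aut\tL$, and maps $L(x,\tau)$ to $L(\phi x,\tau+s(x))$ for a unique $s$. A vertex is determined by the literal sets containing it. This gives the stated formula, and summing over $x\in c$ gives $b'\circ\phi=b+Ms$.
\end{proof}

The next lemma is our form of perfectness. It implies that $Ms=0$ only for $s=0$, which says that the solution group of the homogeneous system is perfect. We write $|\cdot|$ for the size of the support.

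\begin{lem}\label{lem:distance}
If $s\ne0$, then $|Ms|\ge2n$.
\end{lem}
\begin{proof}
Let $T\subseteq[n]$ be non-empty, and put $l=\lceil n/2\rceil\ge2q$. If $|T|\ge l$, consider the $q$-subsets of $T$. Otherwise consider the $q$-sets formed by one fixed point of $T$ and $q-1$ points outside $T$. In both cases at least $\binom l2\ge n$ sets $S$ meet $T$ in an odd number of points.

Let $C_1,\dots,C_r$ be a basis of $N$, acting on functions by translation. Put $s_0=s$. Let $s_j=s_{j-1}+C_js_{j-1}$ if this is non-zero, and $s_j=s_{j-1}$ otherwise. Then $s_j$ is non-zero and invariant under $C_1,\dots,C_j$, and $|Ms_j|\le2|Ms_{j-1}|$. In particular $s_r$ is the indicator of $p^{-1}(T)$ for some non-empty $T$. Each $q$-set has $2\cdot2^r$ equations over it, so $2^r|Ms|\ge|Ms_r|\ge2^r\cdot2n$.
\end{proof}

\begin{prop}\label{prop:family}
The family $(X_b)$ contains an arc-transitive graph, two non-isomorphic asymmetric graphs, and a graph with automorphism group $G$ for every group $G$ of order at most $n-2q$.
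\end{prop}
\begin{proof}
Let $b,b'$ be the indicators of sets $E,E'$ of fewer than $n$ equations. If $b'\circ\phi=b+Ms$, then $|Ms|<2n$, so $s=0$. By Lemma \ref{lem:iso}, the isomorphisms $X_b\to X_{b'}$ are just the automorphisms of $\tL$ which map $E$ onto $E'$. Proposition \ref{prop:marks} now gives all but the first assertion.

For the first, put $b_*(c)=\beta$ when $p(c)=(S,\beta)$. Given $\sigma\in S_n$ and $\tau\in\F^n$, define $\gamma\in\Aut\Lambda$ by
\[
\gamma(i)=\sigma(i),\qquad\gamma(S,\beta)=\Big(\sigma S,\ \beta+\sum_{i\in S}\tau_i\Big).
\]
For every lift $\phi$ of $\gamma$, the pair $(\phi,\tau\circ p)$ is an automorphism of $X_{b_*}$. An arc of $X_{b_*}$ is determined by a variable $x$, two $q$-sets $S,S'$ with $S\cap S'=\{p(x)\}$, and a function $S\cup S'\to\F$. Indeed, the sums of this function over $S$ and $S'$ select the two equations at $x$. Given two arcs, we choose $\sigma$ to match the pairs of sets, then $\tau$ to match the functions, and then the lift $\phi$ to match the variables.
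\end{proof}

\begin{thm}\label{thm:quantum}
For every $m$ there is a connected arc-transitive graph $X$ such that each group $G$ of order at most $m$ is the automorphism group of a connected graph $X_G$ quantum isomorphic to $X$. These graphs have more than one vertex, and $\Qut(X_G)$ is transitive on vertices and on arcs.
\end{thm}
\begin{proof}
Take $q=5$ and $n=m+20$. A connected arc-transitive graph is vertex-transitive, so Propositions \ref{prop:family} and \ref{prop:planar} and Lemma \ref{lem:transfer} apply.
\end{proof}

\subsection{Encoding arbitrary graphs}

The graphs just constructed grow exponentially with $n$. A second substitution uses three fixed ones as gadgets and avoids this growth.

\begin{thm}\label{thm:functor}
There is a constant $C$ and a polynomial-time construction which assigns to each graph $Y$ on $[m]$, $m\ge5$, a graph $Z_Y$ on $C\binom m2$ vertices, with the following properties. Isomorphisms $Z_Y\to Z_{Y'}$ correspond bijectively, and compatibly with composition, to isomorphisms $Y\to Y'$. For fixed $m$, all the $Z_Y$ are quantum isomorphic to one vertex-transitive graph.
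\end{thm}
\begin{proof}
Take $q=5$ and $n=20$. Let $A_*,A_0,A_1$ be the adjacency matrices of the arc-transitive graph and the two asymmetric graphs of Proposition \ref{prop:family}. They have the same order $C>|N|$ and the same degree $r=80\binom{15}4$, so $2r<C$. Let $B$ be the adjacency matrix of the line graph of $K_m$, let $J$ be the $C\times C$ all-ones matrix, and let $E_{ee}$ denote the diagonal matrix units. For a pair $e\subset[m]$ put $Y(e)=1$ if $e$ is an edge of $Y$, and $Y(e)=0$ otherwise. Define $Z_Y$ by
\[
A_{Z_Y}=B\otimes J+\sum_eE_{ee}\otimes A_{Y(e)} .
\]
Let $U_0,U_1$ be quantum isomorphisms from $A_*$ to $A_0,A_1$, with entries in a common algebra. Magic unitaries satisfy $UJ=J=JU$. Hence $\sum_eE_{ee}\otimes U_{Y(e)}$ is a quantum isomorphism to $Z_Y$ from the vertex-transitive graph with adjacency matrix $B\otimes J+I\otimes A_*$.

The neighbourhoods of two vertices in the same block differ in at most $2r$ vertices. For vertices in different blocks $e,e'$ they differ in at least $C$ vertices, since some third pair meets $e$ and misses $e'$. So an isomorphism $Z_Y\to Z_{Y'}$ permutes the blocks by an automorphism of the line graph of $K_m$. By Whitney's theorem \cite{Whi32}, for $m\ge5$ this comes from a unique permutation of $[m]$. That permutation maps $Y$ to $Y'$ because the two gadgets are not isomorphic, and it determines the isomorphism because they are asymmetric. Conversely, every isomorphism $Y\to Y'$ arises in this way.
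\end{proof}

Our quantum isomorphisms come from Theorem \ref{thm:MR}, which gives no control over the C*-algebra. We therefore leave the following open.

\begin{question}
Is there a finite-dimensional quantum isomorphism between an asymmetric graph and a vertex-transitive graph with more than one vertex?
\end{question}

\section{From planar graphs to excluded minors}\label{sec:minors}

It remains to extend Proposition \ref{prop:planar}. Apex vertices and adhesion sets will be removed by deleting a few variables from each equation. A vortex will be collapsed to a single vertex of a new kind, called a hub. The key point, Lemma \ref{lem:rewrite}, is that a hub can absorb any number of ordinary vertices while its parameters stay fixed.

\subsection{Puncturing and short vectors}

To \emph{puncture} a $q$-system at variables $x_1,\dots,x_s$, delete the variables in $\bigcup_i\st(x_i)$ and the equations containing some $x_i$. By (S2) the result is a $(q-s)$-system. A diagram restricts to it: drop the edges with deleted labels, and the vertices with deleted equations, which are then isolated. The new charge is the restriction of the old one.

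\begin{lem}\label{lem:sparse}
Let $\lambda$ and $P$ be sets of equations, and let $x_1,\dots,x_s$ be variables.
\begin{itemize}
\item[(a)] If $h(\lambda)$ is supported in $\bigcup P\cup\bigcup_i\st(x_i)$ and $|\lambda|+|P|+s\le q$, then every equation in $\lambda\setminus P$ contains some $x_i$.
\item[(b)] If every equation in $\lambda$ contains some $x_i$, $h(\lambda)$ is supported in $\bigcup P$, and $|P|+s<q$, then $\lambda\subseteq P$.
\end{itemize}
\end{lem}
\begin{proof}
Suppose that $d\in\lambda\setminus P$ violates (a). By (S1) and (S2), fewer than $q$ variables of $d$ lie in another member of $\lambda$, in a member of $P$, or in some $\st(x_i)$. Any remaining variable of $d$ lies in the support of $h(\lambda)$, a contradiction. For (b), let $d\in\lambda\setminus P$. For each $i$, the equations other than $d$ which contain $x_i$ meet $d$ in at most one variable altogether. The same contradiction follows.
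\end{proof}

Fix $k\ge1$ and put
\[
K=2k+1,\qquad L=2^K\big(K(k+1)+1\big).
\]
From now on $q\ge100K$. Let $\|z\|$ be the least number of equations needed to cover the support of a vector $z$. Call $z$ \emph{short} if $\|z\|\le q/8$.

Call a vector $y$ \emph{null} if $y=h(\mu)$ with $|\mu|\le q/4$. By Lemma \ref{lem:sparse}(a) with $s=0$, the set $\mu=\mu(y)$ is unique, and it lies in every cover of $y$ by at most $q/4$ equations. By the same lemma,
\begin{equation}\label{eq:add}
y,y'\text{ null and }\|y+y'\|\le q/4\ \Longrightarrow\ y+y'\text{ null and }\mu(y+y')=\mu(y)+\mu(y').
\end{equation}
So we obtain an equivalence relation on short vectors by writing $z\approx z'$ when $z+z'$ is null.

A short vector $z$ is \emph{good for} a variable $x$ if
\begin{equation}\label{eq:good}
z=h(\mu)+y+w,\qquad|\mu|\le q/2,\quad\|y\|\le k,\quad\supp w\subseteq\st(x).
\end{equation}
Let $Z$ and $P$ be smallest covers of $z$ and $y$. By Lemma \ref{lem:sparse}(a), each equation of $\mu\setminus Z$ lies in $P$ or contains $x$, so it can be moved into $y$ or $w$. We may thus always take $\mu\subseteq Z$. It follows that, among short vectors, being good for $x$ is invariant under $\approx$. It is also invariant under adding a vector supported in $\st(x)$.

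\subsection{Hubs}

\begin{defn}
Consider a vertex of an embedded multigraph whose half-edges are labelled, in cyclic order, by variables $x_1,\dots,x_l$. It is a \emph{hub} if the corner before each $x_j$ is given a vector $z_j$, its \emph{state}, such that
\[
\|z_j\|\le K,\qquad z_j\text{ is good for }x_j,\qquad z_j+x_j\approx z_{j+1}\qquad(j\in\mathbb Z/l).
\]
The \emph{charge} of the hub is $\sum_j\mu(z_j+x_j+z_{j+1})$. A \emph{diagram with hubs} is an embedded multigraph with edges labelled by variables, in which each vertex is either a hub or an \emph{ordinary} vertex satisfying the conditions for a diagram. Its charge is the sum of the charges of the hubs and of the terms $\epsilon_u\delta_{c(u)}$.
\end{defn}

Applying $h$ to the charge of a hub gives $\sum_jx_j$, so the total charge $\lambda$ still satisfies $h(\lambda)=0$. By \eqref{eq:add}, replacing a state by an equivalent vector $z$ with $\|z\|\le K$ does not change the charge. Hubs survive puncturing as long as $q$ stays at least $100K$. We restrict the states, and merge the two corners next to a deleted label, whose states have become equivalent. Goodness persists because a surviving variable keeps all its equations. Once more the charge restricts.

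\begin{lem}\label{lem:rewrite}
Let $x_1,\dots,x_r$ be consecutive labels at a hub, all in one equation $c$, and let $T$ be the set of these labels. Let $x_1',\dots,x'_{r'}$ be a possibly empty sequence of variables such that either
\begin{itemize}
\item[(a)] all $x_i'$ lie in $T$ and $\sum x_i'=\sum x_j$, or
\item[(b)] $|T|\ge L$, all $x'_i$ lie in $c$ and $\sum x_i'=\sum x_j+h_c$.
\end{itemize}
After replacing $x_1,\dots,x_r$ by this sequence we again have a hub. Its charge is unchanged in case (a), and changes by $\delta_c$ in case (b).
\end{lem}
\begin{proof}
Put $z=z_1$ and let $Z$ be a smallest cover of $z$. We have $z_j\approx z+x_1+\dots+x_{j-1}$, so $z$ is good for every $x\in T$. Write $z=h(\mu_x)+y_x+w_x$ as in \eqref{eq:good}, with $\mu_x\subseteq Z$, and let $P_x$ be a cover of $y_x$ by at most $k$ equations. We must find new states, each covered by at most $K$ equations, which are equivalent to the vectors $z+x_1'+\dots+x_i'$ and are good for the following labels.

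In case (a) goodness is automatic. If $|T|=1$, the states $z_1$ and $z_2$ suffice. Otherwise take distinct $x,\bar x\in T$. By Lemma \ref{lem:sparse}(a), the set $\mu_x+\mu_{\bar x}$ is a disjoint union $\nu_0\cup\nu\cup\bar\nu$, where $\nu_0\subseteq P_x\cup P_{\bar x}$, the members of $\nu$ contain $x$, and those of $\bar\nu$ contain $\bar x$. Put $z'=z+h(\mu_x+\nu)\approx z$. Then
\[
z'=y_x+w_x+h(\nu)=y_{\bar x}+w_{\bar x}+h(\nu_0)+h(\bar\nu).
\]
Outside the members of $P_x\cup P_{\bar x}$, the support of $z'$ therefore lies in $\st(x)\cap\st(\bar x)=c$. So the vectors $z'+x_1'+\dots+x'_i$ are covered by $2k+1=K$ equations, and we take them as states.

In case (b) there is a subset $T'\subseteq T$ with $|T'|>K(k+1)$ on which $\mu_x$ has a constant value $\mu$. Put $z'=z+h(\mu)\approx z$. This vector is covered by $Z$. For each $d\in Z$ choose $k+1$ points of $(d\cap\supp z')\setminus c$, or all of them if there are fewer. At most $K(k+1)$ points are chosen. By (S3), some $x\in T'$ has none of them in $\st(x)$, so $P_x$ covers them all. If $k+1$ points were chosen in $d$, two of them lie in the same member of $P_x$, which must be $d$. Hence $P_x$ covers the whole of $\supp z'\setminus c$. The vectors $z'+x_1'+\dots+x_i'$ are then covered by $k+1$ equations and are good for every variable of $c$, as is $z$. We take them as states.

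In both cases, \eqref{eq:add} shows that the old labels contribute $\mu(z_1+\sum x_j+z_{r+1})$ to the charge, and the new ones contribute $\mu(z_1+\sum x_i'+z_{r+1})$. Since $\mu(h_c)=\delta_c$, the last assertion follows.
\end{proof}

\begin{prop}\label{prop:hubs}
Let $g,t\ge0$. If $q$ is large enough in terms of $g$, $t$ and $k$, then every diagram with at most $t$ hubs over a $q$-system, embedded in a closed surface of Euler genus at most $g$, has charge zero.
\end{prop}
\begin{proof}
Suppose not. Choose a counterexample with the fewest odd vertices, then the fewest ordinary vertices, and then the fewest edges. It is connected and has an edge. We may assume that all its faces are discs, since capping off a regular neighbourhood does not increase the Euler genus.

\emph{Step 1: there are no odd vertices, and we do not have both $g=0$ and $t\le1$.}
By minimality, none of (R1)--(R3) applies at an ordinary vertex. There is no face of length $1$ at a hub either. The states on the two outer sides of such a loop are equivalent, so the loop could be deleted.

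Call a face a \emph{lens} if it has length $2$, with one corner at a hub and one at an ordinary vertex. Group the edges at an ordinary vertex $u$ into \emph{bundles}, the maximal runs in which successive edges bound a lens. If all corners at $u$ are lenses, there is one bundle. The edges of a bundle with more than one edge are consecutive at a hub, so Lemma \ref{lem:rewrite} allows us to redraw that bundle with other labels.

Suppose that $u$ is odd. If one of its bundles had at least $L$ different labels, Lemma \ref{lem:rewrite}(b) would make $u$ even without changing the total charge. At least $q$ different labels occur at $u$, so $u$ has at least $q/L$ bundles.

Suppose that $u$ is even and has at most three bundles. By Lemma \ref{lem:rewrite}(a) we can remove repeated labels within each bundle. Every remaining label then occurs in exactly two bundles. By the same lemma we can order the bundles so that the labels shared by two of them are nested around a corner between them. Repeated use of (R3) now isolates $u$, which can be deleted. This contradicts minimality.

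So, provided that $q\ge4L$, each ordinary vertex $u$ has $n_u\ge4$ bundles, and $n_u$ is the number of its corners which are not lenses. Let $t'$ be the number of hubs, and let $t_f$ be the number of corners of the face $f$ at hubs. Start from Euler's formula $\sum_v(4-\deg v)+\sum_f(4-|f|)=4\chi$. Move $-1$ from each hub to the face at each of its corners. A lens then contributes $+1$, which we move to its ordinary vertex. We obtain
\begin{equation}\label{eq:euler}
\sum_{u\text{ ordinary}}(4-n_u)+\sum_{f\text{ not a lens}}(4-|f|-t_f)=4\chi-4t'\ge8-4g-4t .
\end{equation}
Every term on the left is at most $0$. For faces with $t_f=0$ this is the argument of Lemma \ref{lem:reduced}. For the other faces it holds because lenses and faces of length $1$ are excluded. An odd vertex contributes at most $4-q/L$, so there is none once $q>4L(g+t+1)$. If $g=0$ and $t\le1$, the right-hand side of \eqref{eq:euler} is positive, which is impossible. In particular the proposition holds in that case.

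\emph{Step 2: induction on $g$ and, for fixed $g$, on $t$.}
All ordinary vertices are now even, so the edges with a given label have even degree at each of them. These edges therefore split into cycles avoiding the hubs and \emph{strands}. A strand is a path or cycle which begins and ends at hubs and otherwise passes through ordinary vertices.

Suppose that some strand, with label $x$, joins two different hubs or is a non-contractible cycle. Choose a state next to each of its two ends, and a cover of each state by at most $K$ equations. Puncture at $x$ and at one variable of each of these equations. The strand and its ordinary vertices disappear. It leaves an arc in the surface which meets the restricted diagram only at its ends, in corners whose states we may take to be $0$.

If the arc joins different hubs, contract it. The two hubs merge into one and their charges add, so there are at most $t-1$ hubs. If the arc is a non-contractible closed curve, split its hub at the two corners into two hubs, and move these off the curve. Again the charge is unchanged. Cutting along the curve and capping off leaves one or two surfaces of smaller Euler genus, each with at most $t+1$ hubs. In either case the restricted charge is zero by induction. So every equation in the original charge $\lambda$ contains one of at most $2K+1$ given variables. As $h(\lambda)=0$, Lemma \ref{lem:sparse}(b) gives $\lambda=0$, a contradiction.

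Otherwise every strand is a contractible cycle. Fix a hub and a lift of it to the universal cover of the surface, and lift its strands from there. They close up, and form a planar diagram with one hub and no odd vertices. By Step 1 the hub has charge zero. This holds for every hub, so again $\lambda=0$.
\end{proof}

\subsection{Vortices and tree decompositions}

\begin{prop}\label{prop:minor}
For every proper minor-closed class $\cF$ there is $q_0$ such that, over any $q$-system with $q\ge q_0$, every diagram carried by a member of $\cF$ has charge zero.
\end{prop}
\begin{proof}
Take $t$ from Theorem \ref{thm:RS} and put $k=t$. We may delete all loops.

First let the diagram be carried by $F_0\cup F_1\cup\dots\cup F_t$, with no apex vertices. Assign each edge to one of the $F_i$. We turn each vortex into a hub. Let $v_1,\dots,v_r$ be its boundary vertices and $W_1,\dots,W_r$ its bags. Start with $z=0$ and do the following for $j=1,\dots,r$. Add to $z$, in their order along the disc, the labels of the half-edges of $F_0$ at $v_j$. Then \emph{retire}, one at a time, each vertex $u$ whose last bag is $W_j$, adding $\partial u=\epsilon_uh_{c(u)}$ to $z$.

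At any moment, $z$ is the sum of the labels already read at unretired vertices and the labels of the vortex edges with exactly one retired end. During stage $j$, every unretired vertex involved in this sum lies in $W_j$. Hence $\|z\|\le k$ throughout, so $z$ is good for every variable. At the end $z=0$.

Discard the edges and inner vertices of the vortex, and contract its disc to a point. This point is a hub, with the values of $z$ just before each label as states. By \eqref{eq:add} its charge is the sum of $\epsilon_u\delta_{c(u)}$ over the vertices of the vortex. Proposition \ref{prop:hubs} now shows that the total charge is zero if $q$ is large.

In general we use induction on the number of bags in a tree decomposition whose adhesion sets have size at most $t$ and whose torsos are subgraphs of $t$-nearly embeddable graphs. Let $W$ be a leaf bag and $A$ its adhesion set, with $A=\emptyset$ if there is only one bag. Put
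\[
\lambda_W=\sum_{u\in W\setminus A}\epsilon_u\delta_{c(u)} .
\]
Puncture at one variable of $c(v)$ for each vertex $v$ of the diagram which lies in $A$ or is an apex vertex of this torso. These vertices disappear. What is left of $W\setminus A$ is a union of components of the restricted diagram, and it has charge zero by the first part of the proof. So every equation of $\lambda_W$ contains one of at most $2t$ given variables.

Return to the unpunctured diagram. For $v\in A$ let $y_v$ be the sum of the labels of the edges from $v$ to $W\setminus A$. Then $y_v$ is supported in $c(v)$, and $h(\lambda_W)=\sum_{v\in A}y_v$. If $q>3t$, Lemma \ref{lem:sparse}(b) gives
\[
\lambda_W=\sum_{v\in A}\epsilon'_v\delta_{c(v)}
\]
for some bits $\epsilon_v'$. If there is only one bag, we are done. Otherwise note that the vectors $y_v+\epsilon'_vh_{c(v)}$ sum to zero. For each variable $x$, pair up the vertices $v\in A$ whose vector contains $x$, and join each pair by a new edge labelled $x$. Delete $W\setminus A$, and replace $\epsilon_v$ by $\epsilon_v+\epsilon'_v$ for $v\in A$. The result is a diagram with the same charge. Its new edges lie in the torso of the neighbouring bag, so the induction hypothesis applies.
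\end{proof}

\begin{thm}\label{thm:main}
Let $\cF$ be a proper minor-closed class of graphs and let $m\in\N$. There is a connected arc-transitive graph $X$, with more than one vertex, such that every group $G$ of order at most $m$ is the automorphism group of a connected graph $X_G$ with $X_G\equiv_\cF X$. In particular $\equiv_\cF$ is not the isomorphism relation.
\end{thm}
\begin{proof}
Choose an odd $q\ge\max(5,q_0)$, with $q_0$ as in Proposition \ref{prop:minor}, and put $n=4q+m$. Take $X$ and the graphs $X_G$ from Proposition \ref{prop:family}. They are connected by Lemma \ref{lem:iso}, and $X_G\equiv_\cF X$ by Proposition \ref{prop:minor} and Lemma \ref{lem:count}. For the trivial group, $X_G$ is asymmetric and so is not isomorphic to $X$.
\end{proof}

\begin{thebibliography}{AMRSSV19}

\bibitem[AGS12]{AGS12} G.~Arzhantseva, E.~Guentner and J.~\v{S}pakula, \emph{Coarse non-amenability and coarse embeddings}, Geom. Funct. Anal. 22 (2012), 22--36.

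\bibitem[AMRSSV19]{AMRSSV19} A.~Atserias, L.~Man\v{c}inska, D.~E.~Roberson, R.~\v{S}\'amal, S.~Severini and A.~Varvitsiotis, \emph{Quantum and non-signalling graph isomorphisms}, J. Combin. Theory Ser. B 136 (2019), 289--328.

\bibitem[BGMSW25]{BGMSW25} M.~Brannan, D.~Gromada, J.~Matsuda, A.~Skalski and M.~Wasilewski, \emph{A quantum Frucht's theorem and quantum automorphisms of quantum Cayley graphs}, arXiv:2503.11149.

\bibitem[CFI92]{CFI92} J.-Y.~Cai, M.~F\"urer and N.~Immerman, \emph{An optimal lower bound on the number of variables for graph identification}, Combinatorica 12 (1992), 389--410.

\bibitem[CM24]{CM24} A.~Chan and W.~J.~Martin, \emph{Quantum isomorphism of graphs from association schemes}, J. Combin. Theory Ser. B 164 (2024).

\bibitem[Die17]{Die17} R.~Diestel, \emph{Graph Theory}, 5th ed., Springer, 2017.

\bibitem[DRS23]{DRS23} J.~van Dobben de Bruyn, D.~E.~Roberson and S.~Schmidt, \emph{Asymmetric graphs with quantum symmetry}, arXiv:2311.04889.

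\bibitem[Dvo10]{Dvo10} Z.~Dvo\v{r}\'ak, \emph{On recognizing graphs by numbers of homomorphisms}, J. Graph Theory 64 (2010), 330--342.

\bibitem[Fru39]{Fru39} R.~Frucht, \emph{Herstellung von Graphen mit vorgegebener abstrakter Gruppe}, Compositio Math. 6 (1939), 239--250.

\bibitem[Gro24]{Gro24} D.~Gromada, \emph{Quantum symmetries of Hadamard matrices}, Trans. Amer. Math. Soc. 377 (2024).

\bibitem[GS96]{GS96} Y.~Gurevich and S.~Shelah, \emph{On finite rigid structures}, J. Symbolic Logic 61 (1996), 549--562.

\bibitem[Lov67]{Lov67} L.~Lov\'asz, \emph{Operations with structures}, Acta Math. Acad. Sci. Hungar. 18 (1967), 321--328.

\bibitem[LMR20]{LMR20} M.~Lupini, L.~Man\v{c}inska and D.~E.~Roberson, \emph{Nonlocal games and quantum permutation groups}, J. Funct. Anal. 279 (2020), 108592.

\bibitem[MR20]{MR20} L.~Man\v{c}inska and D.~E.~Roberson, \emph{Quantum isomorphism is equivalent to equality of homomorphism counts from planar graphs}, Proc. 61st IEEE FOCS (2020), 661--672.

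\bibitem[NS26]{NS26} D.~Neuen and T.~Seppelt, \emph{Distinguishing graphs by counting homomorphisms from sparse graphs}, preprint, 2026.

\bibitem[Rob22]{Rob22} D.~E.~Roberson, \emph{Oddomorphisms and homomorphism indistinguishability over graphs of bounded degree}, arXiv:2206.10321.

\bibitem[RS03]{RS03} N.~Robertson and P.~D.~Seymour, \emph{Graph minors. XVI. Excluding a non-planar graph}, J. Combin. Theory Ser. B 89 (2003), 43--76.

\bibitem[SZ24]{SZ24} W.~Slofstra and L.~Zhang, \emph{Operator solutions of linear systems and small cancellation}, preprint, 2024.

\bibitem[Whi32]{Whi32} H.~Whitney, \emph{Congruent graphs and the connectivity of graphs}, Amer. J. Math. 54 (1932), 150--168.

\end{thebibliography}

\end{document}
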